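# Strong factorization and toroidalization by weighted blow-ups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic zero and in every dimension, any two birational smooth projective varieties have a common iterated weighted blow-up along smooth centres. The main step is the weighted form of the toroidalization conjecture: every dominant map becomes toroidal after weighted blow-ups of its source and target.

## 1. Introduction

We work over an algebraically closed field $K$ of characteristic zero.

Thaddeus [Th] showed that two GIT quotients separated by one wall are related by a blow-up followed by a blow-down. He observed that these blow-ups are weighted in general, even for $\mathbb G_m$ acting on a smooth variety. Crossing several walls gives a zigzag of blow-ups and blow-downs. Włodarczyk [W1] and Hu–Keel [HK] obtained such a zigzag for every birational map of smooth projective varieties, and this led to the weak factorization theorem [AKMW, W2].

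Hironaka's *strong factorization problem* [Hi, Ch. 0, §6] asks whether all the blow-ups can be made to precede all the blow-downs. We show that they can, if weighted blow-ups are allowed.

An *orbifold* is a smooth separated Deligne–Mumford stack of finite type over $K$ with generically trivial stabilizers. It is *projective* if its coarse space is. A *tower* is a finite composition of stack-theoretic weighted blow-ups along smooth centres (§2). These include ordinary blow-ups and root constructions.

**Theorem A (weighted strong factorization).** *Let $\varphi:X\dashrightarrow Y$ be a birational map of connected projective orbifolds, for example of smooth projective varieties. There are a projective orbifold $Z$ and towers $Z\to X$ and $Z\to Y$ compatible with $\varphi$.*

**Theorem B (weighted toroidalization).** *Let $\varphi:X\dashrightarrow Y$ be a dominant rational map of connected projective orbifolds. There are towers $X'\to X$ and $Y'\to Y$, and simple normal crossings divisors on $X'$ and $Y'$, such that $\varphi$ lifts to a log smooth (that is, toroidal) morphism $X'\to Y'$. The divisors can be required to contain the preimages of given proper closed subsets of $X$ and $Y$.*

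Theorem A has a consequence that does not mention stacks.

**Corollary C.** *Every birational map $X\dashrightarrow Y$ of smooth projective varieties factors as*
$$X\leftarrow X_1\leftarrow\cdots\leftarrow Z\to\cdots\to Y_1\to Y,$$
*where $Z$ is a smooth projective variety and the other terms are projective varieties with abelian quotient singularities. Each arrow is a weighted blow-up: étale locally on its target, it is the toric morphism given by a star subdivision of a simplicial cone.*

### Previous results

- In dimension three, Cutkosky [C2] proved toroidalization with ordinary blow-ups. Tschinkel and Zhang [TZ] recently proved Oda's toric conjecture in that dimension, and hence strong factorization for threefolds.
- For *toric* varieties of any dimension, Adiprasito and Pak [AP] proved weighted strong factorization.
- Local versions are known in all dimensions [C1, Ka, BB].
- Every dominant morphism becomes toroidal after birational modifications of source and target [AK, ATW1]. Those modifications are not known to be towers over the given varieties, so they do not yield a factorization.
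- Toroidalization by blow-ups, posed in [AKMW, Problem 6.2.1], is known for morphisms that are already locally toroidal [Ah].

To my knowledge, neither strong factorization nor toroidalization by blow-ups was known for general maps in dimension at least four, with or without weights.

The unweighted conjectures, including Oda's, are not proved here. Our centres may also meet the locus where $\varphi$ is an isomorphism.

### Method

We make $X$ and $Y$ log smooth over a common auxiliary base $B$, starting from a point and adjoining one function $g$ at a time. The central step (§4) resolves $g$ *modulo functions algebraic over $K(B)$*, using global weighted centres. When $\dim B=\dim Y$, the map between the two towers is toroidal. In the birational case, [AP] then finishes the proof.

Several ideas are borrowed. The invariant in §4 is modelled on those for ideals in [ATW2, Mc, Qu, ABTW]. Computing on the $\mathbb G_m$-torsor over a weighted blow-up follows [W3]. Monomializing invariant ideals by modifying the base is due to [ATW1]; we prove the version we need. Treating one function at a time with logarithmic derivations occurs, locally, in [BB]. Section 5 follows the fibration by pointed curves in [AK].

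## 2. Conventions and quoted results

Orbifolds may be disconnected. We write $\bar X$ for the coarse space. Points are closed, "locally" means étale locally, and $\mathcal O_p$ is the henselian local ring.

A *pair* is an orbifold $X$ with a normal crossings divisor $D_X$ whose components are smooth. Its interior is $X^\circ=X\setminus D_X$. We write $\Omega_X$ for the sheaf of **logarithmic** one-forms. A *chart* is a smooth morphism $U\to X$ from a variety, with the pulled-back boundary.

A *monomial* is a meromorphic function that is invertible on the interior. Locally it is a unit times $z^\gamma$, where $z=(z_1,\dots,z_s)$ are boundary equations and $\gamma\in\mathbb Z^s$. A *monomial ideal* is a nonzero ideal locally generated by monomials.

A morphism of pairs $f:X\to B$ satisfies $f(X^\circ)\subset B^\circ$. It is *log smooth* if $f^*\Omega_B\to\Omega_X$ is a subbundle inclusion, and *log étale* if this map is an isomorphism. In the log étale case $D_X=f^{-1}(D_B)$, because a regular top form cannot generate $\det\Omega_X$ at a boundary point.

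### Weighted blow-ups

A *weighted centre* is a smooth, closed, nowhere dense substack $W$ together with ideals $I_m$ $(m\ge0)$ that are trivial outside $W$. Near each point of $W$ they must have the form
$$I_m=(t^\alpha: a\cdot\alpha\ge m),$$
where $t_1,\dots,t_c$ are part of a coordinate system and cut out $W$, and the $a_i$ are positive integers. The weighted blow-up is the stack-theoretic Proj of $\bigoplus I_m$; see [ATW2, W3]. Over a chart $U$ it is $[\tilde U/\mathbb G_m]$, where
$$\tilde U=\{t_i=e^{a_i}t_i'\}\subset U\times\mathbb A^1_e\times(\mathbb A^c_{t'}\setminus0).$$
It takes projective orbifolds to projective orbifolds. It is *ordinary* if all $a_i=1$, and it is a root construction if $c=1$.

On a pair we require that the boundary components be coordinate hyperplanes in the same coordinate system. The new boundary is the preimage of $D_X\cup W$. Thus the ordinary blow-up of a divisor just adds it to the boundary.

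A blow-up is *toroidal* if all the $t_i$ are boundary equations. A toroidal tower $\pi:X'\to X$ satisfies $\pi^*\Omega_X=\Omega_{X'}$.

### Quoted results

**(Q1)** Given a nowhere dense closed subset of a pair, some tower of ordinary blow-ups puts its preimage in the boundary. This is Hironaka's theorem, which applies to orbifolds by functoriality [Ko, Ch. 3].

**(Q2)** Finitely many $\mathbb Q$-divisors supported on the boundary become totally ordered near every point after a toroidal tower of ordinary blow-ups [Go]. Hence finitely many monomials on charts can be made totally ordered by divisibility at each point, and monomial ideals can be made invertible.

**(Q3)** Two rational triangulations of the same geometric complex have a common iterated stellar subdivision at rational points [AP, Theorem 1.1].

**(Q4)** The formal fibres of an excellent henselian local ring are geometrically integral [EGA, 18.9.1].

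**(Q5)** A derivation of a Noetherian domain containing $\mathbb Q$ preserves its normalization [Se].

**(Q6)** An orbifold with abelian stabilizers acquires a smooth coarse space after a tower of ordinary blow-ups and root constructions [Be]. This is used only for Corollary C.

The next lemma is standard; compare [GS].

**Lemma 2.1.** *Let $X,Y$ be pairs such that $Y^\circ$ is a scheme. Let $X\to\bar Y$ be a morphism sending $X^\circ$ into $Y^\circ$.*

*(a) It lifts to $Y$ after root constructions along $D_X$.*

*(b) Suppose it identifies $\bar X$ with $\bar Y$ and $X^\circ$ with $Y^\circ$, and that corresponding boundary components have generic stabilizers of the same order. Then $X\cong Y$.*

*Proof.* Locally on $\bar Y$, write $Y=[V/G]$ with $V$ smooth and $G$ finite. Pull $V$ back to a $G$-torsor over $X^\circ$, and let $X_V$ be the normalization of $X$ in it. A lift exists if $X_V\to X$ is étale. Lifts are unique, since $X$ is normal and $Y$ is separated, so they glue.

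In (a), Abhyankar's lemma makes $X_V\to X$ étale. In (b), it is étale in codimension one, hence étale by purity. By symmetry we obtain mutually inverse morphisms. ∎

## 3. Log smooth morphisms

Let $f:X\to B$ be log smooth, with $B$ connected. Put $\Omega_{X/B}=\Omega_X/f^*\Omega_B$. Its dual $\mathcal F=\mathcal F_X$ is the sheaf of relative logarithmic vector fields.

### Standard coordinates

At each point $p$ there are coordinates $(x_1,\dots,x_r,y,z)$, with $z$ the boundary equations, and a subspace $L\subset\mathbb Q^s$, such that $f^*\Omega_B$ is spanned by the $dy_j$ and the $d\log z^\gamma$ with $\gamma\in L$. We call such coordinates, algebraic or formal, *standard*.

To find them, write the boundary equations of $B$ as $\epsilon_i z^{\gamma_i}$ with $\epsilon_i$ units. Rescale $z$ by units so that $\epsilon_i=1$ for a maximal linearly independent set of the $\gamma_i$. Take for $y$ the remaining functions $\epsilon_i-\epsilon_i(p)$ and the non-boundary coordinates of $B$. Log smoothness says that $(y,z)$ is part of a coordinate system. Any completion $x$ will do, and we call the members of a completion *leaf coordinates*.

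The forms $dy_j$ and $d\log z_i$ remain independent on $\tilde U$ when the $t_i$ are taken among the $x$ and $z$. Therefore:

**(3.1)** *A weighted blow-up whose centre is locally given by leaf coordinates and boundary equations preserves log smoothness over $B$.*

From now on $d$ denotes the **relative** differential, with values in $\Omega_{X/B}$. In standard coordinates, $\mathcal F$ is spanned by the $\partial/\partial x_j$ and the *diagonal fields* $\sum c_i z_i\,\partial/\partial z_i$ with $c\in L^\perp$. Functions vanishing at $p$ are part of a system of leaf coordinates exactly when their differentials are independent at $p$.

A *relative constant* is a meromorphic function $P$ with $dP=0$. On a chart, this means that $P$ is algebraic over $K(B)$. An ideal is *invariant* if $\mathcal F$ preserves it. Every proper invariant ideal at $p$ lies in $(y,z)$.

**Lemma 3.2.** *Let $J\subset\mathcal O_p$ be an invariant ideal.*

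*(a) $J$ is generated by elements of the form $Pz^\gamma$, with $P$ a relative constant.*

*(b) Let $g\in\mathcal O_p[1/z_1\cdots z_s]$, and let $M$ be a monomial with $\mathcal Fg\subset MJ$. Then $g=P+Mu$, with $P$ a relative constant and $u\in J$.*

*Proof.* We argue formally and then descend.

For $\chi\in\mathbb Z^s/(L\cap\mathbb Z^s)$, let $S_\chi\subset K[[y,z]]$ consist of the series whose $z$-exponents lie in $\chi$. Expand $h\in\hat{\mathcal O}_p$ as
$$h=\sum h_{\beta,\chi}x^\beta,\qquad h_{\beta,\chi}\in S_\chi.$$
An invariant ideal containing $h$ contains every $h_{\beta,\chi}$. Indeed, the formula $h|_{x=0}=\sum_\beta(-x)^\beta\partial_x^\beta h/\beta!$ separates the powers of $x$. The diagonal fields separate the classes $\chi$ modulo each power of the maximal ideal, and ideals are closed.

Let $A$ be the henselization at the origin of $K[y,z^\gamma:\gamma\in L\cap\mathbb N^s]$. Its elements are relative constants, and $\hat A=S_0$. By Dickson's lemma, each $S_\chi$ is generated over $\hat A$ by finitely many elements $m_i=z^{\gamma_i}$.

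*Claim: for any proper ideal $I$ and $C=\mathcal O_p/I$, the map $C\otimes_A\hat A\to\hat C$ is injective.*

The ring $C$ is a filtered colimit of local $A$-algebras $C_0$ that are essentially of finite type and have completion $\hat C$. The ring $R=C_0\otimes_A\hat A$ is Noetherian and flat over $C_0$, with integral fibres by (Q4). Its associated primes are therefore the $\mathfrak qR$ with $\mathfrak q\in\operatorname{Ass}C_0$. All of them lie in the maximal ideal $\mathfrak m_{C_0}R$. So $R$ embeds in its localization there, and hence in the completion of that localization, which is $\hat C$. This proves the claim.

Consider a linear equation $\sum a_ic_i=c$ in $\hat C$, with $c_i,c\in C$. By the claim and faithful flatness, if it is solvable with $a_i\in\hat A$, then it is solvable with $a_i\in A$. If $c=0$, the solutions in $A$ generate those in $\hat A$.

For (a), apply this to $\sum a_im_i=0$ modulo $J$. It shows that $\hat J\cap S_\chi$ is generated by elements $\sum a_im_i\in J$ with $a_i\in A$. Each of these is a relative constant times $m_1$. As $\chi$ varies they generate $\hat J$, and hence $J$.

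For (b), choose $\delta\in\mathbb N^s$ so that $h=z^\delta g$ and $z^\delta M$ are regular. Put $I=z^\delta MJ$, an invariant ideal. The hypothesis gives $h_{\beta,\chi}\in\hat I$ unless $\beta=0$ and $\chi=[\delta]$. Thus $h\equiv\sum a_im_i$ modulo $\hat I$, where the $m_i$ generate $S_{[\delta]}$. Solve this congruence with $a_i\in A$, and put $P=z^{-\delta}\sum a_im_i$. ∎

### Modifying the base

A *base change* of $f$ will mean towers $\pi:X'\to X$ and $B'\to B$, with a log smooth lift $f':X'\to B'$ such that
$$\pi^*\Omega_{X/B}=\Omega_{X'/B'}.$$
A toroidal tower over $X$, with $B'=B$, is an example.

**Lemma 3.3.** *For any proper closed $T\subset B$ there is a base change, by ordinary blow-ups, such that the preimage of $T$ lies in $D_{B'}$.*

*Proof.* By (Q1), it suffices to lift one ordinary blow-up $B'\to B$ with connected centre. Its ideal $I$ is locally $(y_1,\dots,y_c,v_1,\dots,v_l)$, where the $v_i$ define the boundary components containing the centre.

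If $l=0$, blow up the smooth preimage of the centre.

If $l>0$, first use (Q2) to make $(v_1,\dots,v_l)\mathcal O_X$ invertible. Near its zero locus, $I\mathcal O_X$ is then $(y_1,\dots,y_c,m)$ with $m$ a monomial. The $y_j$ and the boundary equations are part of a coordinate system, and $(y_1,\dots,y_c)$ is invariant.

An irreducible component of the zero locus lies in exactly one boundary component. It is therefore smooth, with local ideal $(y_1,\dots,y_c,z_i)$. Blow it up and divide the pulled-back ideal by the exceptional ideal. The result is trivial outside the $z_i$-chart, where it is
$$(y_1/z_i,\dots,y_c/z_i,\ m/z_i).$$
This has the same form as before, and the sum of the multiplicities of its components has dropped by one. Repeat until the ideal is trivial.

In both cases we obtain $I\mathcal O_{X'}=\mathcal O(-E)$, where $E$ is the sum of the pulled-back exceptional divisors, not counting the initial toroidal tower. This gives $f':X'\to B'$.

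All centres were invariant, so $\mathcal F$ lifts to logarithmic vector fields on $X'$. Dually, the surjection $\pi^*\Omega_X\to\pi^*\Omega_{X/B}$ extends to $\Omega_{X'}$. Let $\mathcal K$ be the kernel of the extension, a subbundle of $\Omega_{X'}$.

Each blow-up contributing to $E$, and also $B'\to B$, increases the log canonical divisor by $c$ times its exceptional divisor. Hence
$$\det\mathcal K=(\pi^*f^*\det\Omega_B)(cE)=f'^*\det\Omega_{B'}$$
as subsheaves of their common generic stalk. The natural map $f'^*\Omega_{B'}\to\mathcal K$ is therefore an isomorphism. ∎

Call a subscheme $V$ of a chart *transversal* if it is cut out by functions whose relative differentials are independent along $V$. Then $V\to B$ is log smooth. After a base change, the preimage $V'$ is transversal and $\mathcal F_{V'}$ is the pullback of $\mathcal F_V$.

**Corollary 3.4.** *Given finitely many invariant ideals on transversal subschemes of charts, there is a base change, by ordinary blow-ups, after which each is locally zero or generated by one monomial.*

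*Proof.* By Lemma 3.2(a), on a finite étale cover the ideals have finitely many generators $Pz^\gamma$, with $P\neq0$ algebraic over $K(B)$. Apply Lemma 3.3 to the poles of the coefficients of the minimal polynomials of all the $P$ and $P^{-1}$. On the new interior these functions are integral, hence regular. So each $P$ becomes a monomial. Finish with (Q2). ∎

## 4. Resolving a function modulo relative constants

**Proposition 4.1.** *Let $f:X\to B$ be a log smooth morphism of projective pairs, with $B$ connected. Let $g\in\mathcal O(X^\circ)$ satisfy $dg\ne0$ on every component. There are towers over $X$ and $B$, with a log smooth lift $X'\to B'$, such that $dg$ is locally a monomial times a nowhere vanishing section of $\Omega_{X'/B'}$.*

Choose a divisor $\Delta$ supported on $D_X$, with local equation $M$, such that
$$\omega=dg/M$$
is regular. Call $p$ *bad* if $\omega(p)=0$. We will modify $X$, $B$ and $\Delta$ until there are no bad points. Under base change, $\Delta$ is pulled back. The definitions and lemmas that follow take place on charts.

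### Weightings

A *primitive* at $p$ is an element $u\in\hat{\mathfrak m}_p$ with $d(Mu)=dg$.

Every bad point has a primitive in $\mathcal O_p$. To see this, take standard coordinates and $M=z^\mu$, and write $g=P+Mu$ by Lemma 3.2(b). For a diagonal field $\xi$, the ratio $\xi M/M$ is a scalar, and
$$0=\omega(\xi)(p)=u(p)\,\xi M/M.$$
So $u(p)M$ is a relative constant, which we move into $P$.

A *weighting* at $p$ assigns nonnegative rational weights to a system of formal standard coordinates. It defines a monomial valuation $\nu$ on $\hat{\mathcal O}_p$. Order the leaf coordinates so that their weights satisfy $w_1\ge w_2\ge\cdots$. This sequence, continued by zeros, is the *type* of the weighting. Types are ordered lexicographically.

A weighting is *admissible* if $p$ is bad and $\nu(u)\ge1$ for some primitive $u$. This does not depend on the choice of the equation $M$.

We use two elementary facts.

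**(W1)** A field in $\mathcal F$ that kills $x_1,\dots,x_{j-1}$ lowers $\nu$ by at most $w_j$. Indeed, it is a combination of diagonal fields and of the $\partial/\partial x_l$ with $l\ge j$.

**(W2)** Suppose $\nu(h)\ge w_l>0$ and $h$ has a nonzero linear term in $x_l$. Then replacing $x_l$ by $h$ does not change $\nu$. Indeed, the automorphism $x_l\mapsto h$ maps each ideal $\{\nu\ge t\}$ into itself, and hence onto itself because the ring is Noetherian.

### Contact charts

**Definition 4.2.** Let $w=(w_1,\dots,w_k,0,\dots)$ be rational, with $\frac12\ge w_1\ge\dots\ge w_k>0$ and $k\ge0$. A *contact chart of type $w$* is a chart $U$ with the following data:

- functions $x_1,\dots,x_k$ and commuting fields $\partial_1,\dots,\partial_k\in\mathcal F(U)$ with $\partial_ix_j=\delta_{ij}$;
- an equation $M$ of $\Delta$ with $\partial_iM=0$;
- multi-indices $\beta^j\in\mathbb N^j\subset\mathbb N^k$ with $w\cdot\beta^j=1-w_j$, for $1\le j\le k$.

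Since $\beta^j\ne0$, the functions $\phi_j=M^{-1}\partial^{\beta^j}g$ are regular. We require the equalities of ideals
$$(\phi_1,\dots,\phi_j)=(x_1,\dots,x_j)\qquad(1\le j\le k).\tag{1}$$

For any primitive $u$ we have $\phi_j=\partial^{\beta^j}u$. So condition (1) does not see the ambiguity in the choice of $u$.

Let $V=\{x_1=\dots=x_k=0\}$, a transversal subscheme. Call $\alpha\in\mathbb N^k$ *low* if $w\cdot\alpha<1$. For each of the finitely many low $\alpha$, let $J_\alpha\subset\mathcal O_V$ be the smallest invariant ideal containing

- $(M^{-1}\partial^\alpha g)|_V$, if $\alpha\neq0$;
- $M^{-1}\xi(g|_V)$ for all $\xi\in\mathcal F_V$, if $\alpha=0$.

Let $Z_U\subset V$ be the common zero set of the $J_\alpha$.

Contact charts pull back under base change. They also pull back locally along smooth maps of charts, since these are locally products. In both cases the type is unchanged, and $V$, $J_\alpha$ and $Z_U$ pull back.

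**Lemma 4.3.** *Let $q$ be a point of a contact chart of type $w$. Suppose that $\nu$ is an admissible weighting at $q$, in coordinates $(x',y,z)$, of type $w'\le w$. Then $w'=w$ and $q\in V$. Moreover, without changing $\nu$, we may take $x'_j=x_j$ for $j\le k$.*

*Proof.* Let $u$ be a primitive with $\nu(u)\ge1$. Let $j\le k$, and suppose inductively that $w_i'=w_i$ and $x_i'=x_i$ for $i<j$. Then $w_j'\le w_j$.

By (W1), each $\partial_i$ with $i\le j$ lowers $\nu$ by at most $w_i$. Hence
$$\nu(\phi_j)\ge1-w\cdot\beta^j=w_j.$$
By (1), $\nu(x_j)\ge w_j$. In particular $x_j(q)=0$.

As $dx_1,\dots,dx_j$ are independent, $x_j$ has a nonzero linear term in some $x_l'$ with $l\ge j$. Therefore
$$w_j\le\nu(x_j)\le w_l'\le w_j'\le w_j.$$
By (W2) we may replace $x_l'$ by $x_j$, and then interchange the indices $l$ and $j$. This completes the induction. The remaining entries of $w'$ vanish because $w'\le w$. ∎

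**Lemma 4.4.** *Let $q\in V$. Let $\nu$ be a weighting of type $w$ at $q$ whose first leaf coordinates are $x_1,\dots,x_k$, and let $\nu_V$ be the induced monomial valuation on $\hat{\mathcal O}_{V,q}$. Then $\nu$ is admissible if and only if*
$$\nu_V(J_\alpha)\ge1-w\cdot\alpha\quad\text{for all low }\alpha.\tag{2}$$

*Proof.* For $h\in\hat{\mathcal O}_q$ we have
$$\nu(h)\ge1\iff\nu_V(\partial^\alpha h|_V)\ge1-w\cdot\alpha\ \text{ for all low }\alpha.\tag{3}$$
The forward implication follows from (W1). For the converse, consider the ring homomorphism $\tau(h)=\sum_{\beta\in\mathbb N^k}(-x)^\beta\partial^\beta h/\beta!$. It kills $x_1,\dots,x_k$ and does not lower $\nu$, so $\nu(\tau h)\ge\nu_V(h|_V)$. Now use Taylor's formula $h=\sum_\alpha x^\alpha\tau(\partial^\alpha h)/\alpha!$.

The leaf coordinates of $V$ have weight zero, so the ideals $\{\nu_V\ge t\}$ are invariant. For a primitive $u$ we have
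$$M^{-1}\partial^\alpha g=\partial^\alpha u\quad(\alpha\neq0),\qquad M^{-1}\xi g=\xi u+u\,\xi M/M.$$
Together with (3), this shows that admissibility implies (2).

Conversely, assume (2). Every $\alpha$ with $|\alpha|\le1$ is low, and the corresponding $J_\alpha$ vanish at $q$. So $q$ is bad. Choose a primitive $u$.

Lemma 3.2(b), applied on $V$, gives $u_0\in J_0$ with $d(Mu_0)=d(g|_V)$. Then $M(u|_V-u_0)$ is a formal relative constant on $V$. It is therefore a Laurent series $c(y,z)$ whose $z$-exponents lie in $L$. The same series is a formal relative constant on $U$, and $c/M\in\hat{\mathfrak m}_q$. Replace $u$ by $u-c/M$, so that $u|_V=u_0$. Now (2) and (3) give $\nu(u)\ge1$. ∎

The two lemmas have the following consequence.

**(4.5)** *On a contact chart of type $w$, every admissible weighting has type at least $w$. One of type $w$ exists at $q$ if and only if $q\in Z_U$.*

For the "if" part, give $y$ and $z$ weight $1$, and recall that proper invariant ideals lie in $(y,z)$.

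**Lemma 4.6.** *Every bad point $p$ has an étale neighbourhood $U$ that is a contact chart with $p\in Z_U$.*

*Proof.* Take standard coordinates, $M=z^\mu$, and a primitive $u\in\mathcal O_p$. The $\partial_i$ will be the coordinate fields. Give $y$ and $z$ weight $1$, and put $w_0=\frac12$.

Suppose $w_i$ and $\beta^i$ have been chosen for $i<j$, and that (1) holds for these indices. Suppose also that $\nu(u)\ge1$ when $x_j,\dots,x_r$ all receive weight $w_{j-1}$. This holds for $j=1$, because $u|_{y=z=0}$ has order at least two.

For $\alpha\in\mathbb N^{j-1}$ with $w\cdot\alpha<1$, put
$$u_\alpha=\partial^\alpha u|_{x_1=\dots=x_{j-1}=0},\qquad n_\alpha=\operatorname{ord}_p(u_\alpha|_{y=z=0}).$$
By hypothesis, $n_\alpha w_{j-1}\ge1-w\cdot\alpha$.

If all $n_\alpha$ are infinite, stop with $k=j-1$. This happens at the latest when $j=r+1$. Giving the remaining leaf coordinates weight zero is then admissible, so $p\in Z_U$ by (4.5).

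Otherwise put
$$w_j=\max_\alpha\frac{1-w\cdot\alpha}{n_\alpha}\le w_{j-1}.$$
Choose $\alpha$ attaining the maximum, and let $n=n_\alpha$. After a linear change of $x_j,\dots,x_r$, we have $\partial_j^nu_\alpha(p)\ne0$. By Hensel's lemma, $\partial_j^{n-1}u_\alpha$ is a unit times $x_j-\psi(x_{j+1},\dots,x_r,y,z)$. Replace $x_j$ by $x_j-\psi$, and set $\beta^j=(\alpha,n-1)$.

These changes do not affect $x_i$ or $\partial_i$ for $i<j$, nor the numbers $n_\alpha$. The last change does not affect $\partial_j$. So the inductive hypotheses hold for $j+1$. ∎

For a bad point $p$, let $w(p)$ be the least type of an admissible weighting. It exists by (4.5) and Lemma 4.6. It is independent of the chart, because contact charts pull back along smooth maps.

The values $w(p)$ have at most $\dim X$ nonzero entries, and they satisfy
$$(1+\beta^j_j)\,w_j=1-\sum_{i<j}\beta^j_iw_i>0 .$$
For fixed $w_1,\dots,w_{j-1}$, the right side has finitely many possible values. Hence *there is no infinite strictly increasing sequence of such types*.

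### Proof of Proposition 4.1

Cover the bad locus by finitely many charts from Lemma 4.6, and let $w$ be the least of their types. By (4.5), every bad point has $w(p)\ge w$. The set
$$Z=\{p\text{ bad}: w(p)=w\}$$
is closed. It equals $Z_U$ on the charts of type $w$ and misses the other charts.

It suffices to make $Z$ empty while keeping $w(p)\ge w$ at all bad points. The least type then increases strictly, which can happen only finitely often.

**Step 1: monomialize the coefficients.** Apply Corollary 3.4 and (Q2) to the ideals $J_\alpha$. After a base change, one of the following holds near each point of $V$, on each chart of type $w$.

- **(i)** All $J_\alpha$ are zero. Then $Z=V$.
- **(ii)** Each nonzero $J_\alpha$ is generated by some $z^{\gamma_\alpha}$, and among the vectors $\gamma_\alpha/(1-w\cdot\alpha)$ there is a componentwise least one, $b$. Then
$$Z=\bigcup_{b_i>0}V\cap\{z_i=0\}.$$

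Call such contact charts *monomial*. Case (i) requires $k\ge1$, since $dg\ne0$.

We now remove the irreducible components of $Z$ one at a time. No further base change is needed to do so.

**Step 2: define the centre.** Let $W$ be an irreducible component of $Z$. If $W\not\subset D_X$, then $W=V$ locally. Otherwise $W$ lies in exactly one boundary component $\{z_i=0\}$, and locally $W=V\cap\{z_i=0\}$. In both cases $W$ is smooth. We treat the second case; for the first, omit $z_i$ throughout.

At $q\in W$, let $\nu$ be the weighting with
$$\nu(x_j)=w_j\quad(j\le k),\qquad\nu(z_i)=1/b_i,$$
and all other weights zero. By Lemma 4.4 it is admissible, and $1/b_i$ is the least weight of $z_i$ for which this is true.

Suppose a second monomial contact chart gives $\nu'$ and $b_i'$. Pass to a common chart. By Lemma 4.3, $\nu'$ can be written using the coordinates $x_1,\dots,x_k$ of the first chart. Minimality gives $1/b_i'\ge1/b_i$. By symmetry $b_i'=b_i$, and so $\nu'=\nu$.

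The number $b_i$ is locally constant on $W$, hence constant. Choose $N>0$ such that $N$, $a_j=Nw_j$ and $a=N/b_i$ are integers. The ideals $\{\nu\ge m/N\}$ are generated by monomials in $x_1,\dots,x_k,z_i$, and we have shown that they agree on overlaps. They define a global weighted centre supported on $W$.

**Step 3: blow up.** Let $\pi:X'\to X$ be the weighted blow-up, with exceptional divisor $E$. By (3.1), $X'\to B$ is log smooth. Put $\Delta'=\pi^*\Delta+NE$.

Away from $E$ we keep the old charts. Near $W$, shrink $U$ so that $W$ is given by $x_1=\dots=x_k=z_i=0$. We use the chart $\tilde U$ of $X'$ given by
$$x_j=e^{a_j}x_j',\qquad z_i=e^az_i',\qquad(x',z_i')\ne0,$$
with $M'=e^NM$. We claim that $\tilde U$ is a monomial contact chart of type $w$.

First, $dg/M'$ is regular. Indeed, at each point of $W$ there is a primitive with $\nu(u)\ge1$. It pulls back to $e^Nu'$, and $dg/M'=du'+u'\,d\log M'$.

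Next, let $\partial_j'$ be the lift of $e^{a_j}\partial_j$ that kills $e$. These are commuting relative logarithmic fields. They kill $M'$ and satisfy $\partial'_jx'_l=\delta_{jl}$. With the same multi-indices $\beta^j$, we obtain the regular functions
$$\phi_j'=e^{-a_j}\phi_j.$$
On $\{x_1'=\dots=x_{j-1}'=0\}$, the function $e$ is not a zero divisor, and $\phi_j$ is a unit times $x_j$. So $\phi_j'$ is a unit times $x_j'$ there. This proves (1) on $\tilde U$.

Finally, consider $\tilde V=\{x'=0\}$. It is empty if $W\not\subset D_X$. Otherwise $z_i'$ is a unit on $\tilde V$, and $\tilde V\to V$ is log smooth. Forming the smallest invariant ideal commutes with log smooth pullback and with multiplication by a monomial. Therefore
$$J'_\alpha=e^{-N(1-w\cdot\alpha)}J_\alpha\mathcal O_{\tilde V}.$$
So $\tilde U$ is monomial. In the new vector $b'$, the entry for $e$ is $ab_i-N=0$, and the other entries are unchanged.

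By (4.5), all bad points of $X'$ still satisfy $w(p)\ge w$. The new locus $Z'$ has no component contained in $E$, and $Z'\setminus E=Z\setminus W$. Thus $Z'$ has one component fewer than $Z$, and it is again covered by monomial contact charts. Repeating Steps 2 and 3 makes $Z$ empty. ∎

## 5. Adjoining a function to the base

**Proposition 5.1.** *Under the hypotheses of Proposition 4.1, there are a tower $X'\to X$, a connected projective pair $C$ with $K(C)=K(B)(t)$, and a log smooth morphism $X'\to C$ that induces $f$ on $K(B)$ and sends $t$ to $g$.*

*Proof.* By Proposition 4.1 we may assume that $dg/M$ vanishes nowhere. This property survives base change.

**Step 1: choose sections.** By Lemma 3.2(b), $X$ has a finite cover by connected étale charts on each of which $g\in P+M\mathcal O$ for some relative constant $P$. Choose a monic squarefree polynomial $F\in K(B)[t]$ whose roots include $0$ and all these $P$.

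By Lemma 3.3, we may assume that the coefficients of $F$ are regular on $B^\circ$ and that its discriminant is invertible there. Now take $n$-th roots of all boundary components of both $B$ and $X$. This is a base change. For sufficiently divisible $n$, Abhyankar's lemma shows that $F$ splits locally on $B$:
$$F=\prod_j(t-P_j).$$
The differences $P_i-P_j$ with $i\neq j$ are monomials. By (Q2), we may assume that each of them divides or is divisible by $M$ at every point of $X$.

The following condition now holds.

$(*)$ *Near each point there is a monomial $M$ such that $dg/M$ is regular and nowhere zero, at least one $g-P_j$ is divisible by $M$, and every $g-P_j$ not divisible by $M$ is a monomial.*

Indeed, suppose that $M$ divides $g-P_i$ but not $g-P_j$. Then $P_i-P_j$ properly divides $M$, so $g-P_j$ is a unit times $P_i-P_j$.

Choose an effective boundary divisor on $B$, with local equation $m$, such that all $mP_j$ are regular. Let $C_0\to B$ be the $\mathbb P^1$-bundle with local fibre coordinate $mt$. Its boundary consists of the preimage of $D_B$ and the section at infinity. Then $(C_0,t)$ also satisfies $(*)$: take $M=1/m$ at finite points and $M=t$ at infinity.

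**Step 2: separate the sections.** The following procedure applies to both $(X,g)$ and $(C_0,t)$.

When $M$ divides $g-P_j$, write $g-P_j=Mx_j$. Since
$$dg/M=dx_j+x_j\,d\log M,$$
the function $x_j$ is either a unit or a leaf coordinate. Let $H$ be the closure of $\{F(g)=0\}\subset X^\circ$. Its local branches are the smooth divisors $\{x_j=0\}$.

Suppose that the maximal number of branches through a point is $l\ge2$. Near such a point, call their equations $x_1,\dots,x_l$. The differences $x_i-x_j=(P_j-P_i)/M$ are monomials. If two monomials have monomial difference, one divides the other. Hence
$$(x_1,\dots,x_l)=(x_1,c)$$
for a monomial $c$. This ideal defines the $l$-fold locus of $H$.

An irreducible component of this locus lies in exactly one boundary component. It is therefore smooth, with local ideal $(x_1,z_i)$ where $z_i$ divides $c$. Blow it up, and let $e$ be a local exceptional equation. By (3.1), log smoothness over $B$ is preserved.

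Condition $(*)$ holds with $Me$ in place of $M$. Indeed, $e$ divides $x_1,\dots,x_l$, so $dg/(Me)$ is regular. The other $g-P_j$ remain monomials. The field $e\,\partial/\partial x_1$ is a relative logarithmic field on the blow-up, and it sends $g$ to a unit times $Me$.

The strict transforms of the branches lie in the $z_i$-chart. There the ideal of the $l$-fold locus is $(x_1/z_i,c/z_i)$. So the sum of the multiplicities of its components drops by one. After finitely many steps $l$ drops, and eventually $H$ is smooth.

Now add $H$ to the boundary, which preserves log smoothness by (3.1). Then:

$(**)$ *All $g-P_j$ are monomials, and at each point some $d\log(g-P_j)$ is nonzero.*

On the branch $\{x_j=0\}$, this follows by evaluating on $x_j\,\partial/\partial x_j$. Off $H$, it follows by choosing $j$ such that $M$ divides $g-P_j$.

Let $X'$ and $C$ be the results of this procedure for $X$ and $C_0$.

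**Step 3: map $X'$ to $C$.** The interior of $C$ is $\{F\ne0\}\subset B^\circ\times\mathbb A^1$. So $(f,g)$ defines a morphism $X'^\circ\to C^\circ$.

Since $0$ is a root of $F$, the function $mg$ is a monomial on $X'$. After a toroidal tower, it or its inverse is regular at each point, and we obtain a morphism $X'\to C_0$.

Each centre of codimension two in $C\to C_0$ is locally defined by two functions that are invertible over $C^\circ$. Its ideal therefore pulls back to a monomial ideal on $X'$. Applying (Q2) repeatedly gives a morphism of pairs $h:X'\to C$. These toroidal towers preserve $(**)$.

The sheaf $\Omega_{C/B}$ is a line bundle. The map $h^*\Omega_{C/B}\to\Omega_{X'/B}$ sends the regular section $d\log(t-P_j)$ to $d\log(g-P_j)$. By $(**)$, this map vanishes nowhere. As $C$ and $X'$ are log smooth over $B$, it follows that $h$ is log smooth. ∎

## 6. Toroidalization

**Lemma 6.1.** *Let $X\to B$ be log smooth and $Y\to B$ log étale, where all three are connected projective pairs. Let $\varphi:X\dashrightarrow Y$ be a dominant rational map over $B$. Then the normalization $\Gamma$ of the closure of its graph in $X\times\bar Y$ is the blow-up of a monomial ideal on $X$.*

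*Proof.* The map $\bar Y\to\bar B$ is finite over the interior. Hence $\rho:\Gamma\to X$ is finite and birational over $X^\circ$, and so it is an isomorphism there.

Since $X$ is smooth and $\rho$ is projective and birational, $\Gamma$ is the blow-up of an ideal $I=\rho_*\mathcal O_\Gamma(-A)$. Here $A$ is a sufficiently large multiple of an effective exceptional divisor whose negative is relatively ample. Its components lie over $D_X$.

Let $\xi$ be any logarithmic vector field on an étale chart of $X$. We show that $\xi$ is regular on $\Gamma$.

The closure of the graph in $X\times_BY$ has étale charts whose coordinate rings $R$ are generated by local functions on $X$ and on $Y$. Let $h$ be a local function on $Y$. Since $Y\to B$ is log étale, the absolute differential of $h$ is $\sum c_i\eta_i$, where $c_i\in\mathcal O_Y$ and the $\eta_i$ form a basis of $\Omega_B$. Hence
$$\xi(h)=\sum c_i\,\eta_i(\xi)\in R.$$
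So $\xi$ preserves $R$, and by (Q5) it preserves the normalization of $R$. The normalized graph in $X\times_BY$ is proper, quasi-finite and birational over $\Gamma$, so its structure sheaf pushes forward to $\mathcal O_\Gamma$. Thus $\xi$ preserves $\mathcal O_\Gamma$.

Let $\varpi$ be a uniformizer at a component of $A$. Some boundary equation $z$ of $X$ is a unit times a positive power of $\varpi$. Since $\xi z/z$ is regular, so is $\xi\varpi/\varpi$. It follows that $\xi$ preserves $I$.

So $I$ is invariant under all logarithmic vector fields. By Lemma 3.2(a), applied over a point, $I$ is monomial. ∎

**Proof of Theorem B.** Let $g_1,\dots,g_m$ be a transcendence basis of $K(Y)$. Regard each $g_i$ as a rational function on $X\sqcup Y$, by pulling it back along $\varphi$.

By (Q1) we may assume that $X$ and $Y$ are pairs whose interiors are schemes, avoid the given closed subsets, and contain no poles of the $g_i$. Further towers only shrink the interiors.

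The pair $X\sqcup Y$ is log smooth over $\operatorname{Spec}K$. Apply Proposition 5.1 to it with $g_1,\dots,g_m$ in turn. At the $i$-th stage the base has function field $K(g_1,\dots,g_{i-1})$, so $dg_i\ne0$ on both components. We obtain towers $X_1\to X$ and $Y'\to Y$, and log smooth morphisms
$$X_1\to B\leftarrow Y',\qquad K(B)=K(g_1,\dots,g_m),$$
compatible with $\varphi$. Since $\dim Y'=\dim B$, the second morphism is log étale.

By Lemma 6.1 and (Q2), some toroidal tower $X'\to X_1$ maps to the coarse space of $Y'$. Its interior maps into $B^\circ$, and hence into $Y'^\circ$. By Lemma 2.1(a), after root constructions along the boundary this map lifts to $X'\to Y'$.

The composite $X'\to B$ is log smooth, and $\Omega_{Y'}$ is the pullback of $\Omega_B$. Therefore $X'\to Y'$ is log smooth. ∎

## 7. Strong factorization

**Proof of Theorem A.** By Theorem B, we may assume that $\varphi:X\to Y$ is a log étale birational morphism of pairs whose interiors are schemes. It is then an isomorphism on interiors.

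Blow up all boundary strata of $Y$ in order of increasing dimension, and use (Q2) to lift $\varphi$ to a toroidal tower over $X$. We may thus assume that every nonempty intersection of boundary components of $Y$ is connected.

Consider the real vector space with one basis vector for each component of $D_Y$. Let $\Sigma$ be the fan of coordinate cones corresponding to the sets of components that meet. A rational subdivision $\Theta$ of $\Sigma$ defines a representable modification $Y_\Theta\to Y$, which is locally the toric modification given by $\Theta$. Because the strata are connected, the normalized blow-up of any monomial ideal has this form.

Say that a projective pair $W$ *realizes* $\Theta$ if there is a morphism $W\to Y_\Theta$ that identifies the coarse spaces and identifies $W^\circ$ with $Y^\circ$. The boundary components of $W$ then correspond to the rays of $\Theta$. Since $D_W$ has normal crossings, a cone with $c$ rays has dimension $c$. So $\Theta$ is simplicial.

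The pair $Y$ realizes $\Sigma$. Now apply Lemma 6.1 to $\varphi^{-1}$, with base $Y$. It shows that the normalized graph in $Y\times\bar X$ is $Y_{\Sigma'}$ for some subdivision $\Sigma'$. The natural morphism from $X$ to this graph is an isomorphism on coarse spaces. So $X$ realizes $\Sigma'$.

*Claim: if $W$ realizes $\Theta$, and $\Theta'$ is the stellar subdivision of $\Theta$ at a rational ray, then a toroidal weighted blow-up of $W$ realizes $\Theta'$.*

Take the cone whose relative interior contains the ray, and let $E_1,\dots,E_c\subset Y_\Theta$ be the divisors of its rays. Choose positive integers $n_i$ such that the $n_iE_i$ are Cartier and their piecewise linear functions agree on the new ray. Then $Y_{\Theta'}$ is the normalized blow-up of $\sum_i\mathcal O(-n_iE_i)$.

This ideal pulls back to $(z_1^{m_1},\dots,z_c^{m_c})$ on $W$, where $z_i$ defines the boundary component corresponding to $E_i$. Blow up $(z_1,\dots,z_c)$ with weights $a_i$ such that the products $a_im_i$ are all equal. The ideal becomes invertible, so the blow-up maps to $Y_{\Theta'}$. This map is proper, birational and quasi-finite. By Zariski's main theorem it identifies the coarse spaces. This proves the claim.

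Apply (Q3) to the sections of $\Sigma$ and $\Sigma'$ by the hyperplane where the coordinates sum to $1$. The two fans have a common iterated stellar subdivision $\Theta$. By the claim, there are towers $X'\to X$ and $Y'\to Y$ that both realize $\Theta$. They have the same coarse space and the same interior.

An $n$-th root construction along a boundary component multiplies the order of its generic stabilizer by $n$. After such constructions on both sides, these orders agree. Lemma 2.1(b) then gives $X'\cong Y'$, compatibly with $\varphi$. This is the required $Z$. ∎

**Proof of Corollary C.** A weighted blow-up $W'\to W$ gives a representable morphism $W'\to W\times B\mathbb G_m$. Hence every stabilizer in a tower over a variety embeds in a torus, and is abelian.

Apply Theorem A. By (Q6), we can extend both towers by the same further tower so that $Z$ has smooth coarse space. Now pass to coarse spaces throughout, and omit the steps that become isomorphisms.

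At a point of a centre, the ideals $I_m$ are invariant under the abelian stabilizer $G$. So the weighted coordinates can be chosen to be eigenfunctions of $G$. Locally, the morphism of coarse spaces is therefore the star subdivision of the simplicial cone of $\mathbb A^n/G$ at the weight vector. ∎
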